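# The Number of Solutions of the Allen-Cahn Equation

Claude

*Autonomous unpublished manuscript*

**Abstract:** We obtain stretched exponential lower bounds for the number of solutions of the Allen-Cahn Equation over closed manifolds.

## 1 - Introduction.

**1.1 - Main Results.** Let $M$ be a closed, connected manifold of dimension $n\geq2$, and let $\mathcal M$ be its space of smooth metrics, with the $C^\infty$ topology. A property is **generic** if it holds on a countable intersection of dense open sets. For $g\in\mathcal M$ and $\epsilon>0$, the **Allen-Cahn Equation** is
$$-\epsilon\Delta_gu+u^3-u=0.$$
A solution is **non-degenerate** if $-\epsilon\Delta_g+3u^2-1$ is invertible, and its **Morse Index** is the number of negative eigenvalues of this operator. We write $N_k(\epsilon,g)$ for the number of non-degenerate solutions of index $k$.

Smith [20] proved that, for generic $g$ and $\epsilon^{-1}\notin\mathrm{Spec}(-\Delta_g)$, one has $N_k(\epsilon,g)\geq2$ for all $k<\mathrm{Index}(0)$. By Weyl's Law, this gives of the order of $\epsilon^{-n/2}$ solutions in all. Min-max theory likewise provides one pair for each $k$ (c.f. [8]), and the branches issuing from $u=0$ are studied in [3]. For the Neumann problem on an interval there are no other solutions (c.f. [4]). Gluing constructions attach solutions to individual minimal hypersurfaces (c.f. [11] and [17]), but we know of no superpolynomial lower bound for generic metrics. We prove:

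**Theorem 1.1.1**

*If $n=2$, then for generic $g\in\mathcal M$ there exists $\alpha>0$ such that, for all sufficiently small $\epsilon$,*
$$\max_kN_k(\epsilon,g)\geq\exp(\epsilon^{-\alpha}).$$

**Theorem 1.1.2**

*If $n\geq3$, then there is a $C^2$-open and $C^1$-dense subset $\mathcal U\subseteq\mathcal M$ such that, for generic $g\in\mathcal U$, there exist arbitrarily small $\epsilon$ with*
$$\max_kN_k(\epsilon,g)\geq\exp(\epsilon^{-1/45}).$$

**Remark:** Genericity refers to the $C^\infty$ topology in both theorems. One would like the conclusion of Theorem 1.1.1 in every dimension, and we do not prove this. Theorem 1.1.2 requires an elliptic closed geodesic, and it does not cover every small $\epsilon$. We do not claim that the exponents are optimal. □

To prove Theorem 1.1.1, we find exponentially many long closed geodesics whose crossings are polynomially separated. We then show that they define independent homology classes of pairs of sublevel sets of the energy. The linking argument is a quantitative form of the saddle points of Jerrard and Sternberg [9], and its main estimate comes from Crofton's formula. The degree of each class is the index of the geodesic plus its number of crossings, two quantities which also appear in min-max theory (c.f. [13]). Along the way, we extend to surfaces the result of [20], proved there for $n\geq3$, that degenerate non-constant solutions are generically folds.

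To prove Theorem 1.1.2, we construct many approximate solutions with disjoint supports, whose signs may be chosen independently. This uses Maslov's complex WKB method [14]. Nonlinear quasimodes along elliptic geodesics were studied in [1]. The idea of avoiding resonances by moving eigenvalues monotonically is taken from [12] (c.f. also [6]).

Throughout, $h=\sqrt\epsilon$, and $c,C$ are positive constants which may depend on $g$ and change from line to line.

## 2 - Surfaces.

**2.1 - Degenerate Solutions.** In Section 2, $n=2$. We use the Sard-Smale Theorem [19] in its parametric form: if a family of Fredholm maps, with the metric included among the variables, is a submersion along its zero set, then $0$ is a regular value for generic metrics. This holds in the smooth category here because our zero sets are countable unions of sets which are proper over $\mathcal M$ (c.f. [20]), and finitely many variations of the metric suffice over any compact set.

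We call a solution $u$ a **fold** if the kernel of its linearisation is spanned by one function $\varphi$, and $\int u\varphi^3\neq0$. A fold is an isolated critical point of the energy, and its critical groups vanish, since the reduced function has a non-zero cubic term (c.f. [5]).

**Proposition 2.1.1**

*For generic $g$ and all $\epsilon$, every non-constant solution is either non-degenerate or a fold.*

**Proof:** Put $f(u)=u^3-u$. For the metric $wg$, the equation reads $-\Delta_gu+af(u)=0$, where $a=w/\epsilon$. Let $u$ be a non-constant solution and let $L=-\Delta_g+af'(u)$.

No non-zero $\varphi\in\mathrm{Ker}(L)$ vanishes on $u^{-1}(0)$. Indeed, on each nodal domain $\Omega$ of $u$, the operator $L-2au^2$ annihilates the positive function $|u|$, and so is non-negative on $H^1_0(\Omega)$. Testing with such a $\varphi$ would give $\int_\Omega au^2\varphi^2\leq0$.

If $\psi\in\mathrm{Ker}(L)$ annihilates all variations of $a$, then $f(u)\psi=0$, so $\psi=0$ by unique continuation. Thus, for generic metrics, the derivative of the equation in $(\epsilon,u)$ is surjective, and $L$ has nullity at most $1$.

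On the open set where the nullity is at most $1$, consider
$$\Psi(a,u,\varphi)=\big(-\Delta_gu+af(u),\ L\varphi,\ \|\varphi\|_{L^2}^2-1\big).$$
Let $(\psi,\xi,t)$ annihilate the image of $D\Psi$ at a zero. Varying $\varphi$ gives $t=0$ and $\xi=s\varphi$ for some $s\in\mathbb R$. Varying $a$ gives $f(u)\psi+sf'(u)\varphi^2=0$. Restricting to $u^{-1}(0)$ gives $s=0$, and then $\psi=0$ as before.

For generic metrics, the derivative of $\Psi$ in $(\epsilon,u,\varphi)$ is therefore surjective. Having index zero, it is injective. If $\int au\varphi^3$ vanished, we could solve $L\psi=-6au\varphi^2$ with $\psi\perp\varphi$, and $(0,\varphi,\psi)$ would lie in its kernel. This completes the proof. □

**2.2 - Regular Geodesics.** Fix $\iota>0$ much smaller than the convexity radius, and let $K$ be the Gaussian curvature. We say that a unit speed closed geodesic $\gamma:\mathbb R/\ell\mathbb Z\to M$ is **$\delta$-regular** if:

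(1) $\ell\leq1/\delta$ and $\gamma$ vanishes in $H_1(M;\mathbb Z_2)$;

(2) its tangent lines at any two $\iota$-separated times are at least $\delta$ apart in $\mathbb PTM$;

(3) no ball of radius $\delta$ contains the images of three mutually $\iota$-separated times; and

(4) its Jacobi operator $J=-\partial_s^2-K\circ\gamma$ has no eigenvalue in $[-\delta,\delta]$.

By (1), $\gamma$ is two-sided. We count closed geodesics up to reparametrisation, and we write $\gamma_v$ for the geodesic with initial unit vector $v$.

**Proposition 2.2.1**

*For generic $g$, the map $(v,s_1,s_2,s_3)\mapsto(\gamma_v(s_1),\gamma_v(s_2),\gamma_v(s_3))$ is transverse to $\{(p,p,p)\}$ wherever $s_1<s_2<s_3$ and $\gamma_v|_{[s_1,s_3]}$ has no repeated tangent line.*

**Proof:** We may take $s_1=0$. The segment has finitely many self-intersections, so for $i=2,3$ there is a point, shortly before time $s_i$, which it visits only once. Take a conformal variation supported near this point, vanishing along the segment, whose normal derivative is non-negative and not identically zero. This displaces $\gamma_v(s_i)$ normally and leaves the earlier marked points fixed. Together with the variations of $s_2$ and $s_3$, these variations give surjectivity, and the Sard-Smale Theorem applies. □

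**Proposition 2.2.2**

*For generic $g$ and all small $\delta$, there are at least $\exp(\delta^{-c})$ closed geodesics which are $\delta$-regular.*

**Proof:** For generic $g$, the geodesic flow has a hyperbolic closed orbit with a transverse homoclinic orbit ([7], Theorem A and the discussion following it; c.f. also [10]). By the horseshoe theorem ([16], Chapter III), it therefore has a compact hyperbolic set $\hat\Lambda$ on which it is a suspension of the shift of $\{0,1\}^{\mathbb Z}$. The base $\Lambda$ lies in a transverse disc $\Sigma$, and we write $\pi:\{0,1\}^{\mathbb Z}\to\Lambda$ for the coding.

Taking $\hat\Lambda$ near the closure of the homoclinic orbit, we have $\hat\Lambda\cap-\hat\Lambda=\emptyset$. The homology class of a closed orbit is a sum of one term for each letter. Using $0011$ and $000011$ as new letters, we may thus suppose that all closed orbits vanish in $H_1(M;\mathbb Z_2)$. They also satisfy (4) for a fixed $\delta$, because uniform hyperbolicity of the Jacobi equation persists when a small constant is added to $K$.

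If two codes first differ at distance $m$ from the origin, the distance between their images lies in $[ce^{-Cm},Ce^{-cm}]$. For a uniformly random code $x$ and an arc $\beta\subseteq\Sigma$, we claim that
$$\mathbb P\big(d(\pi(x),\beta)\leq t\big)\leq Ct^c,\tag{A}$$
where $c$ depends only on $\Lambda$, and $C$ also depends on bounds for the length and curvature of $\beta$. Indeed, upon cutting $\Lambda$ into small cylinders and $\beta$ into short pieces, we may suppose $\beta$ uniformly transverse to the unstable leaves or to the stable leaves, say the former. Two codes with the same past which satisfy the inequality then have images within $Ct$ of each other. They therefore share $c\log(1/t)-C$ further letters, and (A) follows by Fubini's Theorem.

Now let $x$ be uniform in $\{0,1\}^{\mathbb Z/T}$, with $T$ large. After decreasing $c$, (A) still holds for $t\geq e^{-T/4}$. The closed geodesic of $x$ is divided into arcs indexed by $i\in\mathbb Z/T$. The **$m$-window** at $i$ consists of the letters within distance $m$ of $i$. Below, $D$ denotes the diameter in $\mathbb Z/T$ of the set of indices in question. We define three families of bad events, using constants $b,m_1,D_0,m_2$ to be chosen.

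*Tangencies.* For $i\neq j$, let $A_{ij}(m)$ be the event that the $m$-windows at $i$ and $j$ coincide. Its probability is at most $2^{-m}$. If the tangent lines at two $\iota/2$-separated times of the arcs $i$ and $j$ are within $ce^{-Cm}$, then $A_{ij'}(m)$ occurs for some $j'\neq i$ with $|j'-j|\leq1$. The first family consists of the events $A_{ij}(m_1+\lceil b\log D\rceil)$.

*Distant triples.* Let $B_{ijk}(m)$ be the event that $x$ has the same $m$-windows at $i,j,k$ as some code $x'$ whose geodesic visits a ball of radius $e^{-m}$ at three $\iota$-separated times, in the arcs $i,j,k$ respectively. The indices need not be distinct. The corresponding arcs of $x$ and $x'$ are within $t=Ce^{-cm}$ of each other.

Suppose that $D\geq5m$. One index, say $k$, is then more than $2m$ from the other two. Obtain $\hat x$ by resampling the window of $x$ at $k$. Outside an event of probability $Ct^c$, the arcs $i,j$ of $\hat x$ have tangent lines at least $t^{1/2}$ apart at $\iota/2$-separated times. The places where they come within $Ct$ of each other at such times then lie in boundedly many balls of radius $Ct^{1/2}$. These balls are independent of the window of $x$ at $k$, and $B_{ijk}(m)$ forces the arc $k$ of every code with this window to pass within $Ct$ of one of them. The geodesics reaching a given point in bounded time cross $\Sigma$ along boundedly many arcs of bounded geometry. By (A), therefore,
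$$\mathbb P(B_{ijk}(m))\leq Ce^{-cm}.$$
The second family consists of the events $B_{ijk}(\lceil b\log D\rceil)$ with $D\geq D_0$.

*Nearby triples.* The third family consists of the events $B_{ijk}(m_2)$ with $D<D_0$, modified by requiring $x'$ to avoid the first family. The relevant segments of $x'$ then range over a compact set of segments without repeated tangent lines, depending only on $m_1$ and $D_0$. By Proposition 2.2.1, the exact triple points near this set form a curve in $\Sigma\times\mathbb R^3$. Its projection to $\Sigma$ is an immersion, because the crossings are transverse. Transversality also places $x'$, shifted to $i$, within $C'e^{-m_2}$ of a compact part of this projection. By (A), the event has probability at most $C'e^{-cm_2}$, where $C'$ depends on $m_1$ and $D_0$, but $c$ does not.

Thus an event $B$ with parameter $m$ involves at most $9m$ letters and has probability $O(e^{-c_0m})$, where $c_0\leq\log2$ depends only on $\Lambda$. Put $\kappa=c_0/20$ and $w_B=e^{9\kappa m}\mathbb P(B)$. A given letter is involved in at most $Cm(D+1)$ events of each family and diameter $D$. Take $b=10/c_0$, then $m_1$ and $D_0$ large, and finally $m_2$ large. The weights $w_B$ of the events involving any one letter then sum to at most $\kappa/2$. It follows that
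$$\mathbb P(B)\leq w_B\prod(1-w_{B'}),$$
the product being over the events which share a letter with $B$. By the Lovász Local Lemma [2], no bad event occurs with probability at least $\prod_B(1-w_B)\geq e^{-\kappa T}$.

The geodesic of such a code is $T^{-C}$-regular, and we obtain at least $2^Te^{-\kappa T}/T$ of them. The result follows. □

**2.3 - The Constraints.** Let $\gamma$ be $\delta$-regular, with $\delta$ small. We use the scales
$$r=\delta^{10},\qquad\rho=r^B,\qquad\eta=\rho^B,\qquad\tau=\eta^2.$$
We write $[s]$ for any quantity bounded by $r^{-b}s^{1/b}$, where $b$ is a universal constant independent of $B$. We fix the universal constant $B\geq5$ so large that each $[\rho]$ below is less than $r^{10}$ and each $[\eta]$ is less than $\rho/2$. Lengths and measures are denoted by $|\cdot|$.

A **colouring** of a curve is a function with values $\pm1$ which is locally constant off the curve and changes sign across it. By (1), $\gamma$ has a colouring $\chi$. Let $V$ be its set of double points. There are at most $C\delta^{-2}$ of them, and the ball of radius $\delta$ about each one meets $\gamma$ in two diameters making an angle of at least $c\delta$.

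Let $F(s,y)$ be Fermi coordinates along $\gamma$, and put $I_a=\{s\mid d(\gamma(s),V)\geq a\}$. By (2), two branches which come within $d\leq c\delta^2$ of each other cross within distance $Cd/\delta$. So, for $a\leq4r$, $F$ embeds $I_a\times[-c\delta a,c\delta a]$, and the image meets $\gamma$ only where $y=0$.

Let $\phi_1,\dots,\phi_i$ be orthonormal eigenfunctions spanning the negative space of $J$. Then $i\leq C/\delta$, and every unit vector of this space has bounded $C^3$ norm. Let $\zeta:\mathbb R/\ell\mathbb Z\to[0,1]$ equal $1$ on $I_{4r}$ and $0$ off $I_{3r}$, with $|\zeta'|\leq C/r$. Let $\varsigma(s)$ be the value of $\chi$ on the side $y>0$. For $u\in L^1(M)$, define
$$P_j(u)=\frac12\int\!\!\int_{|y|\leq r^3}\zeta\phi_j\varsigma\cdot(\chi-u)\circ F\,dy\,ds.$$

Near $v\in V$, we refer to geodesics as **lines**. We normalise the Liouville measure $d\lambda$ so that Crofton's formula reads $|\Gamma|=\int\#(\Gamma\cap\lambda)\,d\lambda$ (c.f. [18]). Let $\mathcal L_v$ be the set of lines meeting $B(v,2r^2)$, and define
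$$m_v^\pm(u)=\int_{\mathcal L_v}\Big(1-\frac1\tau\int_{\lambda\cap B(v,r)}|u\mp1|\Big)_+d\lambda,\qquad P_v=m_v^+-m_v^-.$$
Thus $m_v^\pm$ measures the lines which are almost entirely of one colour. The $P_j$ and $P_v$ together define a map
$$P:L^1(M)\to\mathbb R^{k(\gamma)},\qquad k(\gamma)=i+\#V\leq C\delta^{-2}.$$
By Santaló's formula, $P$ is Lipschitz with constant $C/(\delta\tau)$.

Let $\chi'$ be a colouring of a curve $\Gamma$. We call $R\in\,]r/2,2r[$ **good** at $v$ if $\Gamma$ crosses $\partial B(v,R)$ transversally at exactly four points, one within $r^2$ of each point of $\gamma\cap\partial B(v,R)$.

**Proposition 2.3.1**

*If the radii which are not good at $v$ have measure at most $r/4$, then $\min(m_v^+(\chi'),m_v^-(\chi'))\leq4\tau$.*

**Proof:** Let $\mathcal L^\pm$ be the set of lines contributing to $m_v^\pm$. On each of them, the points of the wrong colour have measure less than $\tau/2$. By Fubini's Theorem, there is a good $R<r$ such that at least half of each of $\mathcal L^\pm$ meets $\partial B(v,R)$ at two points of the right colour.

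These two points are antipodal up to $Cr^2$, so they lie in opposite arcs of the circle. Each such line of $\mathcal L^+$ therefore crosses each such line of $\mathcal L^-$, at a point which has the wrong colour for one of them. By Crofton's formula,
$$\tfrac14|\mathcal L^+||\mathcal L^-|\leq\tfrac\tau2\big(|\mathcal L^+|+|\mathcal L^-|\big),$$
and the result follows. □

We also record an elementary fact. Consider a sector at a point $O$, with angle in $[c\delta,\pi-c\delta]$. We say that a line **cuts the corner at scale $d$** if it meets both sides at distances from $O$ in $[d/4,d/2]$. Such lines have measure at least $c\delta^2d$. They stay at least $c\delta^2d$ away from the opposite sector, and from the part of the given sector outside $B(O,d)$.

**Proposition 2.3.2**

*Let $\Gamma$ be a closed, embedded, smooth curve, not necessarily connected, with colouring $\chi'$. If*
$$|\Gamma|\leq\ell+5\eta,\qquad\|\chi'-\chi\|_{L^1}\leq2\rho,\qquad|P(\chi')|\leq\tau,$$
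*then $|\Gamma|\geq\ell-\eta/2$ and $\|\chi'-\chi\|_{L^1}\leq\rho/2$.*

**Proof:** *Step 1: the shape of $\Gamma$.* Put $a=\rho^{1/4}$ and $w=c\delta a$. The set of $s\in I_a$ for which $\Gamma$ misses $F(s,[-w,w])$ has measure at most $C\rho/w$. The other transversals account for all but $[\rho]$ of the length of $\Gamma$. It follows that the part of $\Gamma$ outside the thin strip $F(I_a\times[-w,w])$ has length $[\rho]$. Likewise, the part of $\Gamma$ in this strip over any interval has the length of that interval, up to $[\rho]$.

Consequently, for all $s\in I_{r^2}$ outside a set of measure $[\rho]$, $\Gamma$ crosses $F(s,[-r^3,r^3])$ exactly once, transversally, and at height $|y|\leq w$. Choose such parameters within $[\rho]$ of the two ends of a component of $I_{r^2}$ (one period apart if $V$ is empty). The arc of $\Gamma$ entering the resulting rectangle at one end stays at height $[\rho]$, and so leaves at the other end.

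Four of these arcs cross the annulus $B(v,2r)\setminus B(v,r/2)$, in which $\Gamma$ has length $6r+[\rho]$. By the coarea formula, all radii outside a set of measure $[\rho]$ are good. Since $|P_v(\chi')|\leq\tau$, Proposition 2.3.1 gives $m_v^\pm(\chi')\leq5\tau$.

*Step 2: the crossings.* Choose a good $R>r$ and put $B_v=B(v,R)$. Let $A_1,\dots,A_4$ be the points of $\Gamma\cap\partial B_v$, in cyclic order, and let $X_v$ be the union of the chords $A_1A_3$ and $A_2A_4$.

By parity, a chord of $B_v$ meets $\Gamma$ at least as often as it meets $X_v$, unless it joins opposite arcs of $\partial B_v$ and misses $\Gamma$. Such a chord is of one colour. It also meets $B(v,2r^2)$, because each $A_j$ is joined to this ball within $\Gamma\cap B_v$. These chords therefore have measure at most $m_v^++m_v^-\leq10\tau$. Writing $e_v=|\Gamma\cap B_v|-|X_v|$, we obtain from Crofton's formula
$$e_v\geq-20\tau,\qquad\int\big|\#(\Gamma\cap B_v\cap\lambda)-\#(X_v\cap\lambda)\big|\,d\lambda\leq e_v+40\tau.\tag{B}$$

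*Step 3: the second variation.* Replace each $\Gamma\cap B_v$ by $X_v$. The result consists of one closed curve $\sigma$, which follows $\gamma$ once at height $[\rho]$, together with closed curves of total length $e_0=[\rho]$. The latter enclose an area of at most $Ce_0^2$, and
$$|\Gamma|=|\sigma|+e_0+\sum_ve_v.$$
Parametrise $\sigma$ at constant speed as $F(t+x(t),y(t))$, where $t\in\mathbb R/\ell\mathbb Z$ and $x(0)=0$. Put $Z^2=\|\dot x\|_{L^2}^2+\|y\|_{H^1}^2$. The metric is $(1-Ky^2+O(|y|^3))ds^2+dy^2$. Since $|\sigma|\leq\ell+6\eta$ and $y=[\rho]$, we have $Z=[\rho]$. Since $\|x\|_\infty\leq\ell^{1/2}Z$, we also have
$$|\sigma|^2/\ell-\ell=\|\dot x\|_{L^2}^2+\langle Jy,y\rangle+[\rho]Z^2.$$
By (4),
$$\langle Jy,y\rangle\geq c\delta\|y\|_{H^1}^2-C\sum_j\langle y,\phi_j\rangle^2.$$
By Stokes' Theorem, $P_j(\chi')=\int_\sigma\zeta\phi_j\,y\,ds+O(e_0^2)$. The set where $\zeta\neq1$ has measure at most $Cr\delta^{-2}$, and so
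$$|P_j(\chi')-\langle y,\phi_j\rangle|\leq C\big(r\delta^{-2}Z+r^{-1}\ell Z^2+e_0^2\big).$$
Hence $\sum_j\langle y,\phi_j\rangle^2\leq C\tau^2+Cr^2\delta^{-5}(Z^2+e_0^2)$. Combining these relations with (B) yields
$$|\Gamma|-\ell\geq c\delta Z^2+\tfrac12e_0+\sum_v|e_v|-C\delta^{-2}\tau.$$
This proves the first assertion, and shows that $Z$, $e_0$ and $e_v$ are all $[\eta]$. In particular, the colouring of $\sigma$ is within $[\eta]$ of $\chi$ in $L^1$. Outside the balls $B_v$, it is also within $[\eta]$ of $\chi'$.

*Step 4: inside the balls.* The integral in (B) is now $[\eta]$. After relabelling, $\Gamma\cap B_v$ consists of an arc $\beta$ from $A_1$ to $A_2$, an arc $\beta'$ from $A_3$ to $A_4$, and closed curves. Let $O$ be the crossing point of $X_v$.

A chord with an endpoint between $A_1$ and $A_2$ meets $\beta\cup\beta'$ at least as often as it meets $X_v$. Through each point of $B_v$, such chords fill an angle of at least $c\delta$. The closed curves therefore contribute at least $c\delta^2$ times their length to (B), and so have total length $[\eta]$.

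Suppose that $\beta$ reaches a distance $d$ beyond $A_1A_3$, on the side of $A_4$. The chords on that side with endpoints within $cd$ of $A_1$ and $A_3$ meet $\beta$ at least twice and $X_v$ at most once. They have measure at least $cd^2$, so $d=[\eta]$. The same argument applies to $A_2A_4$ and to $\beta'$. Thus $\beta$ and $\beta'$ lie within $[\eta]$ of the sectors $A_1OA_2$ and $A_3OA_4$ respectively.

Suppose next that $\beta$ misses $B(O,d)$. Unless $d=[\eta]$, the lines cutting the corner $A_1OA_2$ at scale $d$ miss both arcs. All but a set of measure $[\eta]$ of them then miss $\Gamma\cap B_v$, while meeting $X_v$ twice. By (B), $d=[\eta]$ in any case. The same holds for $\beta'$.

The two arcs thus split into four paths, running from the $A_j$ to within $[\eta]$ of $O$, with total length at most $|X_v|+[\eta]$. Each path is minimising up to $[\eta]$, and so lies within $[\eta]$ of the segment $A_jO$. Therefore $\chi'$ agrees with the colouring of $\sigma$ in $B_v$ outside an area $[\eta]$. This completes the proof. □

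**2.4 - Morse Theory.** We normalise the energy on $H^1(M)$ by
$$E(u)=\frac3{2\sqrt2}\int_M\frac h2|\nabla u|^2+\frac1{4h}(1-u^2)^2,$$
and we suppose that $h\leq\eta^{15}$.

**Proposition 2.4.1**

*If $P(u)=0$, $\|u-\chi\|_{L^1}\leq\rho$ and $E(u)\leq\ell+4\eta$, then $E(u)\geq\ell-\eta$ and $\|u-\chi\|_{L^1}<\rho$.*

**Proof:** For smooth $u$, the coarea formula gives (c.f. [15])
$$E(u)\geq\frac34\int_{-1}^1(1-t^2)\,|u^{-1}(t)|\,dt.$$
There is therefore a regular value $t$ with $|t|\leq1-h^{1/6}$ whose level set $\Gamma$ has length at most $E(u)+C\ell h^{1/3}$. The colouring $\chi'=\mathrm{sgn}(u-t)$ satisfies $|u-\chi'|\leq h^{-1/6}|1-u^2|$, so that $\|u-\chi'\|_{L^1}\leq C\ell h^{1/3}$. By approximation, a curve and a colouring with these two bounds also exist when $u$ is only in $H^1$. The Lipschitz bound gives $|P(\chi')|\leq\tau$, and we conclude by Proposition 2.3.2. □

**Proposition 2.4.2**

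*Let $k=k(\gamma)$. There is a continuous map $\Phi$ from a $k$-dimensional disc $D$ into $H^1(M)$ such that:*

*(i) $\|\Phi-\chi\|_{L^1}<\rho$ and $E\circ\Phi\leq\ell+\eta$ on $D$;*

*(ii) $E\circ\Phi\leq\ell-4\eta$ on $\partial D$; and*

*(iii) $P\circ\Phi:(D,\partial D)\to(\mathbb R^k,\mathbb R^k\setminus0)$ has degree $1$.*

**Proof:** Let $D=\{b\in\mathbb R^i\mid|b|\leq\rho^2\}\times[-1,1]^V$. The graph of $y_b=\sum b_j\phi_j$ has length at most $\ell-\delta|b|^2/4$, and one crossing near each $v\in V$. At each crossing, fix one sector of each colour. Given $t_v$, take the sector of colour $-\mathrm{sgn}(t_v)$. Recolour the triangle in it which has two sides of length $|t_v|\rho^2$ along the branches, and a geodesic as third side. We obtain a colouring $\chi_{b,t}$ of a curve $\Gamma_{b,t}$, with
$$|\Gamma_{b,t}|\leq\ell-\delta|b|^2/4-c\delta^2\rho^2\sum_v|t_v|,\qquad\|\chi_{b,t}-\chi\|_{L^1}\leq C\delta^{-2}\rho^2.$$

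Let $d$ be the signed distance to $\Gamma_{b,t}$, and put $\Phi(b,t)=\tanh(d/\sqrt2h)$. This is continuous into $H^1$, because $d$ varies continuously in $C^0$ and $|\nabla d|=1$ almost everywhere. The set $\{|d|<s\}$ has area at most $2s|\Gamma_{b,t}|+C\delta^{-2}s^2$. Integrating in $s$ gives
$$E(\Phi(b,t))\leq|\Gamma_{b,t}|+C\delta^{-2}h,\qquad\|\Phi(b,t)-\chi_{b,t}\|_{L^1}\leq C\delta^{-2}h.$$
This proves (i) and (ii), and shows that $P\circ\Phi$ is within $\tau$ of $P(\chi_{b,t})$.

Now $\sum_jb_jP_j(\chi_{b,t})=\int\zeta y_b^2\geq|b|^2/2$. If $t_v=\pm1$, the lines cutting the recoloured corner at scale $\rho^2$ have colour $\pm1$ throughout $B(v,r)$. By Proposition 2.3.1, it follows that $\pm P_v(\chi_{b,t})\geq c\delta^2\rho^2-4\tau$. The linear homotopy from $P\circ\Phi$ to the identity thus has no zero on $\partial D$, and (iii) follows. □

**Proposition 2.4.3**

*Colourings of distinct $\delta$-regular geodesics are more than $2\rho$ apart in $L^1$.*

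**Proof:** Suppose that $\gamma$ and $\gamma'$ have colourings within $2\rho$. A ball of radius $a\leq c\delta^2$ centred on $\gamma'$ contains an area of at least $c\delta^2a^2$ of each of its colours. Hence $\gamma'$ lies within $[\rho]$ of $\gamma$.

Divide $\gamma$ into $C/\delta$ short arcs. Each arc of $\gamma'$ of length $\iota$ spends a time of at least $c\delta$ within $[\rho]$ of one of them, and so is $[\rho]$-close to $\gamma$ in $\mathbb PTM$. By (2) for $\gamma$, $\gamma'$ is the graph of a function $y$ over a cover of $\gamma$, with $\|y\|_{C^1}=[\rho]$. By (2) for $\gamma'$, the cover is trivial. The geodesic equation gives $\|Jy\|_{L^2}\leq[\rho]\|y\|_{H^1}$, and (4) forces $y=0$. □

**Proposition 2.4.4**

*Let $g$ be as in Proposition 2.1.1, let $\delta$ be small, and let $\epsilon\leq\delta^{300B^2}$. For all $k$, $N_k(\epsilon,g)$ is at least one fifth of the number of $\delta$-regular geodesics with $k(\gamma)=k$.*

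**Proof:** The condition on $\epsilon$ says that $h\leq\eta^{15}$. Write $E^a=\{E\leq a\}$, and use $\mathbb Z_2$ coefficients. Consider the geodesics in question whose lengths lie in an interval $[l,l+\eta]$. Critical points with energy near $l$ are non-constant, hence isolated. They are finite in number, by the Palais-Smale condition. Choose regular values $a\in\,]l-2\eta,l-\eta[$ and $b\in\,]l+2\eta,l+3\eta[$. By Proposition 2.4.2, each geodesic defines a class $[\Phi_\gamma]\in H_k(E^b,E^a)$.

Let $\mathcal N_\gamma=\{u\in E^b\mid\|u-\chi\|_{L^1}<\rho\}$, and let $S_\gamma$ be the zero set of $P$ in $\mathcal N_\gamma$. By Proposition 2.4.1, $S_\gamma$ is closed in $E^b$ and disjoint from $E^a$. Excision and $P$ therefore give a homomorphism
$$H_k(E^b,E^a)\to H_k(E^b,E^b\setminus S_\gamma)\cong H_k(\mathcal N_\gamma,\mathcal N_\gamma\setminus S_\gamma)\to H_k(\mathbb R^k,\mathbb R^k\setminus0)=\mathbb Z_2.$$
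It sends $[\Phi_\gamma]$ to $1$. By Proposition 2.4.3, it sends every other $[\Phi_{\gamma'}]$ to $0$. These classes are thus linearly independent.

By the Morse inequalities [5], to which folds contribute nothing, there are at least as many non-degenerate solutions of index $k$ with energy in $]a,b[$. Finally, let $l$ run through $(5\mathbb Z+j)\eta$, for the best of the five choices of $j$. The intervals $]a,b[$ are then disjoint, and the result follows. □

**Proof of Theorem 1.1.1:** Take $\delta=\epsilon^{1/(300B^2)}$. Since $k(\gamma)$ takes at most $C\delta^{-2}$ values, Propositions 2.2.2 and 2.4.4 give $\max_kN_k\geq c\delta^2\exp(\delta^{-c})$, as desired. □

## 3 - Higher Dimensions.

**3.1 - Elliptic Geodesics.** Now suppose that $n\geq3$, and put $d=n-1$. Let $\mathcal U$ be the set of metrics having an embedded closed geodesic $\gamma$ such that:

(1) all eigenvalues of its linearised Poincaré map are simple and of modulus $1$; and

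(2) the complex Jacobi field $Y_1$ of some eigenvector has real and imaginary parts which are linearly independent at every point.

Let $\ell$ be the length of $\gamma$, let $z$ be arc length, and write the Jacobi equation as $Y''+KY=0$. Put $\omega(Y,W)=Y\cdot W'-Y'\cdot W$, extended bilinearly. Upon conjugating and rescaling eigenvectors, we obtain complex normal Jacobi fields $Y_1,\dots,Y_d$ with
$$Y_k(z+\ell)=e^{i\theta_k}Y_k(z),\qquad\omega(Y_k,Y_l)=0,\qquad\omega(\bar Y_k,Y_l)=2i\delta_{kl}.$$
We call $g$ **Diophantine** if, for some such $\gamma$, $|2\pi j+\alpha\cdot\theta|\geq c|\alpha|^{-C}$ for all $j\in\mathbb Z$ and $\alpha\in\mathbb Z^d\setminus0$.

**Proposition 3.1.1**

*$\mathcal U$ is $C^2$-open and $C^1$-dense, and Diophantine metrics are $C^\infty$-dense in $\mathcal U$.*

**Proof:** Openness holds because $\gamma$ is non-degenerate and simple unimodular eigenvalues of symplectic maps remain unimodular under perturbation.

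Given any metric, perturb a closed geodesic, traversed twice, to an embedded curve of small curvature. Its normal holonomy $R$ lies in $\mathrm{SO}(d)$. In a thin tube, with Fermi coordinates $(z,y)$, interpolate to the metric
$$(1-a^2|y|^2)dz^2+|dy+Ay\,dz|^2,$$
where $A$ is small, antisymmetric and commutes with $R$. This change is $C^1$-small. For suitable $A$, the new holonomy has simple eigenvalues $\mu_k$, with $\mu_1$ not real. If $e_k$ are the corresponding parallel fields, then the Jacobi fields are $e^{\pm iaz}e_k$, with multipliers $e^{\pm ia\ell}\mu_k$. Both (1) and (2) hold for generic $a$.

Finally, adding to $g\in\mathcal U$ a quadratic form in $(y\,dz,dy)$ with coefficients depending on $z$ keeps $\gamma$ geodesic. It adds an arbitrary quadratic form to the Lagrangian of the Jacobi equation. The linearised Poincaré map, and hence $\theta$, therefore depends submersively on $g$. Since almost every $\theta$ is Diophantine, the result follows. □

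**3.2 - The Model Operator.** Fix a Diophantine $g\in\mathcal U$. On the normal bundle of $\gamma$, with fibre variable $x$, consider
$$\mathcal H=-i\hbar\partial_z-\tfrac12\hbar^2\Delta_x+\tfrac12Kx\cdot x.$$
For $\zeta\in\mathbb C^d$ with $\zeta_1\neq0$, put
$$x(z,\zeta)=\sum_k\zeta_kY_k(z)+\zeta_1^{-1}\bar Y_1(z).$$
By (2), the set $\{|\zeta_1|=1,\ \zeta_2=\dots=\zeta_d=0\}$ parametrises an ellipse in each real fibre. These ellipses form an embedded torus $\mathbb T$.

**Proposition 3.2.1**

*Near each ellipse, $\zeta$ is a system of holomorphic coordinates on the complexified fibre. Near $\mathbb T$ there is a function $\Theta=\Theta_1+i\Theta_2$, defined up to real periods, such that*
$$\partial_z\Theta+\tfrac12\nabla\Theta\cdot\nabla\Theta+\tfrac12Kx\cdot x=0.$$
*The vector field $X=\partial_z+\nabla\Theta\cdot\nabla$ annihilates each $\zeta_k$. The period of $\Theta$ around an ellipse is $4\pi$. Along $\mathbb T$, $\Theta_2$ and $d\Theta_2$ vanish, and for real vertical vectors,*
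$$\mathrm{Hess}\,\Theta_2(v,v')=\sum_{k\geq2}\overline{d\zeta_k(v)}\,d\zeta_k(v').\tag{C}$$

**Proof:** Over $\mathbb T$, the Jacobi fields $W=\sum a_k\partial_{\zeta_k}x$ and $\tilde W=\sum\tilde a_k\partial_{\zeta_k}x$ satisfy
$$\omega(\bar W,\tilde W)=2i\sum_{k\geq2}\bar a_k\tilde a_k.$$
If $W(z)=0$, this gives $a_k=0$ for $k\geq2$, and then $a_1=0$ by (2). The first assertion follows.

Since $\omega(\partial_{\zeta_k}x,\partial_{\zeta_l}x)=0$, the form $x'\cdot dx-\frac12(x'\cdot x'+Kx\cdot x)dz$ is closed. It is real along $\mathbb T$. We let $\Theta$ be a primitive which is real on $\mathbb T$. This gives the equation, and shows that $X$ is differentiation in $z$ at fixed $\zeta$. The period is $-2\pi i\,\omega(\bar Y_1,Y_1)=4\pi$. Lastly, $W'=(\mathrm{Hess}\,\Theta)W$, so that (C) is the displayed identity when $W(z)$ and $\tilde W(z)$ are real. □

Write points near $\mathbb T$ as $x=x_0+\hbar^{1/2}v$, where $x_0\in\mathbb T$ and $v$ is normal to the ellipse in its fibre. Let $\mathcal S$ be the space of smooth functions of $(x_0,v)$ which are of Schwartz class in $v$. Put $\xi_k=d\zeta_k(v)$ for $k\geq2$, and let $\mathcal J=\det(\partial x/\partial\zeta)$. Evaluating $\mathcal J$ at $x_0$, define
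$$G=|\mathcal J|^{-1/2}e^{-|\xi|^2/2}\in\mathcal S,\qquad\Xi=\Theta_1/\hbar-\tfrac12\arg\mathcal J.$$
By the real part of the equation for $\Theta$,
$$e^{-i\Theta_1/\hbar}\mathcal He^{i\Theta_1/\hbar}=\tfrac12|\nabla\Theta_2|^2-i\hbar\big(\mathrm{Re}X+\tfrac12\Delta_x\Theta_1\big)-\tfrac12\hbar^2\Delta_x.$$
Since $\nabla\Theta_2$ vanishes on $\mathbb T$ and $\mathrm{Re}X$ is tangent to $\mathbb T$, it follows that
$$e^{-i\Xi}\mathcal He^{i\Xi}=\hbar\big(\mathcal T+O(\hbar^{1/2})\big),$$
where $\mathcal T$ is a symmetric operator independent of $\hbar$. Here and below, an operator remainder stands for a Taylor series whose coefficients are differential operators polynomial in $v$. These preserve $\mathcal S$.

**Proposition 3.2.2**

*The kernel of $\mathcal T:\mathcal S\to\mathcal S$ is $\mathbb CG$, and its image is the orthogonal complement of $G$.*

**Proof:** Since $X\log\mathcal J=\Delta_x\Theta$,
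$$\mathcal H(e^{i\Theta/\hbar}\mathcal J^{-1/2}f)=e^{i\Theta/\hbar}\big(-i\hbar\mathcal J^{-1/2}Xf-\tfrac12\hbar^2\Delta_x(\mathcal J^{-1/2}f)\big).$$
Letting $\hbar$ tend to $0$, we obtain, for $f$ polynomial in $v$,
$$\mathcal T(Gf)=G\big(-iX_0f-\tfrac12\Delta_vf\big).$$
Here $X_0$ is the linearisation of $X$ about $\mathbb T$, so that $X_0z=1$ and $X_0\zeta_1=X_0\xi_k=0$. Thus $\mathcal T$ preserves the filtration by degree in $v$. Being symmetric, it also preserves the associated orthogonal grading.

By (C), the $\xi_k$ are orthogonal and of equal norm for the Gaussian weight $e^{-|\xi|^2}$. Let $H_\alpha$ be the Hermite polynomial with leading term $\xi_2^{\alpha_2}\cdots\xi_d^{\alpha_d}$. The functions
$$Ge^{i\mu z}\zeta_1^{\alpha_1}H_\alpha,\qquad\mu=(2\pi j+\alpha\cdot\theta)/\ell,\qquad j\in\mathbb Z,\quad\alpha\in\mathbb Z\times\mathbb N^{d-1},$$
are single-valued and form an orthogonal basis of eigenfunctions, with eigenvalues $\mu$. As usual for Fourier-Hermite series, $\mathcal S$ consists of the series whose normalised coefficients decay rapidly in $(j,\alpha)$. By the Diophantine condition, $\mu$ vanishes only for $(j,\alpha)=0$, and division by $\mu$ preserves rapid decay. The result follows. □

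**3.3 - Approximate Solutions.** Let $\kappa>0$ be small, and consider the phase
$$\Phi=(1/h-\nu)z+\Xi.$$
The function $e^{i\Phi}$ is single-valued near $\mathbb T$ under two conditions. The first is that $1/\hbar$ lie in a certain arithmetic progression of step $1/2$. The second prescribes $1/h-\nu$ modulo $2\pi/\ell$ in terms of $\hbar$.

Choose $c\kappa^{-2}$ admissible values of $1/\hbar$ in $[\kappa^{-6},2\kappa^{-6}]$, at least $\kappa^{-4}$ apart. By averaging, there is a value of $1/h$ in $[\kappa^{-22},\kappa^{-22}+2\pi/\ell]$ for which $m\geq c/\kappa$ of them admit a choice of $\nu\in[\kappa,2\kappa]$. We fix this $h$, so that $m\geq c\epsilon^{-1/44}$.

For each of these $m$ values, put $\varrho=(h/\hbar)^{1/2}$, which is of order $\kappa^8$, and set $y=\varrho x$ in Fermi coordinates about $\gamma$. The set $\{|v|\leq c/\kappa\}$ becomes a subset of $M$, which we call a **ring**. It has thickness $c\kappa^2\varrho$, whereas the values of $\varrho$ differ by relative amounts of order at least $\kappa^2$. For small $c$, the $m$ rings are therefore disjoint.

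Let $q$ be a smooth function equal to $|v|^2$ on each ring and comparable to $\kappa^{-2}$ elsewhere. We choose it so that $\kappa^2q$ has bounded derivatives of all orders in the metric $g/\epsilon$.

**Proposition 3.3.1**

*Fix $A,s\in\mathbb N$. For small $\kappa$, for $t\in[0,c]$, and for each ring, there is a real function $U_{j,t}$ supported in that ring such that*
$$\big\|(-\epsilon\Delta_g-1+2h\kappa tq)U_{j,t}+U_{j,t}^3\big\|_{H^s}\leq h^A.$$
*Moreover,*
$$U_{j,t}=(2h\kappa)^{1/2}\big(2aG\cos\Phi+O(\kappa)\big),\qquad c\leq a\leq C,$$
*and $U_{j,t}$ and $\partial_tU_{j,t}$ are $O((h\kappa)^{1/2})$, together with all derivatives in the metric $g/\epsilon$.*

**Proof:** In Fermi coordinates, $g^{zz}=1+Ky\cdot y+O(|y|^3)$, and the other coefficients are Euclidean up to $O(|y|^2)$. Since $h=\varrho^2\hbar$,
$$e^{-iz/h}(-\epsilon\Delta_g-1)e^{iz/h}=2\varrho^2\mathcal H+\varrho^3\mathcal R,$$
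where $\mathcal R$ is polynomial in $\hbar\partial_z$ and $\hbar\partial_x$, with coefficients smooth in $(z,x,\varrho,\hbar)$. Both $\hbar^{1/2}$ and $\varrho/\hbar$ are $O(\kappa^2)$. So $\mathcal A_p=e^{-ip\Phi}(-\epsilon\Delta_g-1+2h\kappa tq)e^{ip\Phi}$ satisfies
$$\mathcal A_1=2h\big(\mathcal T-\nu+\kappa t|v|^2+O(\kappa^2)\big),\qquad\mathcal A_p=p^2-1+O(\kappa).$$
We regard $t$, $\nu/\kappa$, $\hbar/\kappa^6$ and $h/\kappa^{22}$ as parameters in a compact set. We seek a formal solution
$$U=(2h\kappa)^{1/2}\sum_{p\text{ odd}}e^{ip\Phi}f_p,\qquad f_{-p}=\bar f_p\in\mathcal S[[\kappa]].$$
It suffices to solve, for every $p$,
$$\mathcal E_p:=\mathcal A_pf_p+2h\kappa\sum_{p_1+p_2+p_3=p}f_{p_1}f_{p_2}f_{p_3}=0.$$
The equations with $|p|\geq3$ determine the corresponding $f_p=O(h\kappa)$ recursively in terms of $f_1$, with finitely many non-zero terms at each order. There remains
$$\mathcal Tf_1+\kappa\big(-\nu/\kappa+t|v|^2+3|f_1|^2\big)f_1+O(\kappa^2)=0.$$

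We take $aG$ as the leading term of $f_1$. By Proposition 3.2.2, the equation can be solved at order $\kappa$ provided that
$$3a^2\int G^4=\int(\nu/\kappa-t|v|^2)G^2.$$
This determines $a\in[c,C]$ when $t\leq c$. At each later order, the only obstruction is the inner product of the error with $G$. Adding a real multiple $bG$ to the previous coefficient of $f_1$ changes this by $6a^2b\int G^4$, and so removes its real part.

The imaginary part vanishes automatically. Indeed, each $\mathcal A_p$ is symmetric for the Riemannian volume, and the sum of $p_4f_{p_1}f_{p_2}f_{p_3}f_{p_4}$ over $p_1+\dots+p_4=0$ vanishes by symmetry. Hence
$$\sum_pp\,\mathrm{Im}\langle\mathcal E_p,f_p\rangle=0.$$
Since $\mathcal E_p=0$ for $|p|\geq3$, this reduces to $\mathrm{Im}\langle\mathcal E_1,f_1\rangle=0$, whose leading term is the required identity.

We thus obtain a formal solution depending smoothly on the parameters. We truncate it at high order and cut it off near the boundary of the ring, where its coefficients are $O(\kappa^\infty)$. The result follows. □

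**3.4 - Exact Solutions.** The $2^m$ sums $\sum_j\pm U_{j,t}$ all have the same square, which we denote by $Q_t$. They therefore share one linearised operator, and it remains to make this operator invertible.

**Proposition 3.4.1**

*Fix $k\in\mathbb N$. For small $\kappa$, there is a smooth metric within $Ch$ of $g$ in the $C^k$ norm which has at least $2^m$ non-degenerate solutions with parameter $\epsilon=h^2$, all of the same Morse Index.*

**Proof:** Let $L$ be a large constant and let $t\in[0,h^{k+1}]$. For a positive function $w$, put $b=w^{4/(n-2)-2}$, and consider
$$\epsilon w^{-1}\Delta_gw-w^{4/(n-2)}+b(1+Lt)Q_t=-1+2h\kappa tq+Q_t.$$
This holds at $t=0$, $w=1$, where its linearisation in $w$ is $\epsilon\Delta_g-\frac4{n-2}+O(h)$. By the maximum principle and the Schauder estimates, this operator has a uniformly bounded inverse in the Hölder norms of $g/\epsilon$. The Implicit Function Theorem gives smooth solutions $w_t$, with $\partial_tw_t$ bounded in those norms. For small $\kappa$, the bound is independent of $L$. In particular, $g_t=w_t^{4/(n-2)}g$ is within $Ch$ of $g$ in $C^k$.

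A function $u$ solves the Allen-Cahn Equation of $g_t$ if and only if $\tilde u=w_tu$ solves
$$(-\epsilon\Delta_g-1+2h\kappa tq+Q_t)\tilde u+b\big(\tilde u^2-(1+Lt)Q_t\big)\tilde u=0.\tag{D}$$
Each of the functions $(1+Lt)^{1/2}\sum_j\pm U_{j,t}$ solves (D) up to $O(h^{A-1})$ in $H^s$. At each of them, the linearisation is
$$H_t=-\epsilon\Delta_g-1+2h\kappa tq+Q_t+2b(1+Lt)Q_t.$$
Its derivative in $t$ is multiplication by a function, and
$$\partial_tH_t\geq2h\kappa q+LQ_t-C_1h\kappa,$$
where $C_1$ is independent of $L$.

For $\sigma>0$, let $\Omega$ be the set of points of the rings where $q\leq C_1+1$ and $|\cos\Phi|\leq\sigma$. By Proposition 3.3.1, if $L$ is large in terms of $\sigma$, then $\partial_tH_t\geq h\kappa$ outside $\Omega$. Since $h\partial_z\Phi=1+o(1)$, every $z$-interval of length $h$ meets $\Omega$ in a set of length at most $C\sigma h$. By the one-dimensional Sobolev inequality,
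$$\int_\Omega f^2\leq C\sigma\int_Mf^2+\epsilon|\nabla f|^2.$$
For a normalised eigenfunction of $H_t$ with eigenvalue at most $1$, the right-hand side is at most $C\sigma$. We fix $\sigma$ small, and then $L$. Every eigenvalue of $H_t$ now increases at a rate of at least $h\kappa/2$ while it lies in $[-1,1]$.

By Weyl's Law, at most $Ch^{-n}$ eigenvalues ever lie in this interval. There is therefore $t\in[0,h^{k+1}]$ for which $H_t$ has no eigenvalue of modulus less than $h^{k+n+3}$.

Take $s>n/2$. By elliptic regularity, $H_t^{-1}$ has norm at most $h^{-C_2}$ on $H^s$, where $C_2$ does not depend on $A$. For $A$ large, the Contraction Mapping Theorem gives an exact solution of (D) within $O(h^{A-1-C_2})$ of each approximate one. These $2^m$ solutions are distinct and non-degenerate, and all have the same index as $H_t$. This completes the proof. □

**Proof of Theorem 1.1.2:** Let $\mathcal U_j$ be the set of $g\in\mathcal U$ such that $\max_kN_k(\epsilon,g)\geq\exp(\epsilon^{-1/45})$ for some $\epsilon<1/j$. It is open, because non-degenerate solutions persist, with their indices, under perturbation. Since $m\geq c\epsilon^{-1/44}$, it is dense in $\mathcal U$ by Propositions 3.1.1 and 3.4.1. The intersection of the $\mathcal U_j$ is the desired generic set. □

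## 4 - Bibliography.

[1] Albin P., Christianson H., Marzuola J. L., Thomann L., Nonlinear quasimodes near elliptic periodic geodesics, arXiv:1103.3253

[2] Alon N., Spencer J. H., *The probabilistic method*, Wiley, (1992)

[3] Andrade J. H., Corona D., Piccione P., Yuan S., Global bifurcation and reconnection of branches for the Allen-Cahn equation on closed manifolds, arXiv:2612.07750

[4] Chafee N., Infante E. F., A bifurcation problem for a nonlinear partial differential equation of parabolic type, *Applicable Anal.*, **4**, (1974), 17–37

[5] Chang K. C., *Infinite dimensional Morse theory and multiple solution problems*, Birkhäuser, (1993)

[6] Colin de Verdière Y., Modes and quasi-modes on surfaces: variation on an idea of Andrew Hassell, arXiv:0902.2095

[7] Contreras G., Oliveira F., Homoclinic orbits for geodesic flows of surfaces, arXiv:2205.14848

[8] Gaspar P., Guaraco M. A. M., The Allen-Cahn equation on closed manifolds, arXiv:1608.06575

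[9] Jerrard R. L., Sternberg P., Critical points via Γ-convergence: general theory and applications, *J. Eur. Math. Soc.*, **11**, (2009), 705–753

[10] Knieper G., Weiss H., $C^\infty$ genericity of positive topological entropy for geodesic flows on $S^2$, *J. Diff. Geom.*, **62**, (2002), 127–141

[11] Liu Y., Pacard F., Wei J., Bouncing Jacobi fields and the Allen-Cahn equation on surfaces, arXiv:2308.06414

[12] Malchiodi A., Montenegro M., Multidimensional boundary layers for a singularly perturbed Neumann problem, *Duke Math. J.*, **124**, (2004), 105–143

[13] Marx-Kuo J., Sarnataro L., Stryker D., Index, intersections, and multiplicity of min-max geodesics, arXiv:2410.02580

[14] Maslov V. P., *The complex WKB method for nonlinear equations I*, Birkhäuser, (1994)

[15] Modica L., The gradient theory of phase transitions and the minimal interface criterion, *Arch. Rational Mech. Anal.*, **98**, (1987), 123–142

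[16] Moser J., *Stable and random motions in dynamical systems*, Princeton University Press, (1973)

[17] Pacard F., Ritoré M., From constant mean curvature hypersurfaces to the gradient theory of phase transitions, *J. Diff. Geom.*, **64**, (2003), 359–423

[18] Santaló L. A., *Integral geometry and geometric probability*, Addison-Wesley, (1976)

[19] Smale S., An infinite dimensional version of Sard's theorem, *Amer. J. Math.*, **87**, (1965), 861–866

[20] Smith G., Bifurcation of solutions to the Allen-Cahn equation, arXiv:1311.2307
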